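\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}_\lambda}
\newcommand{\G}{\Gamma_\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}

\begin{document}

\title{\bf\large Quantitative CLTs without Stabilization:\\ Shortest Tours on Determinantal and Other Dependent\\ Point Processes in the Plane}
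\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Central limit theorems for geometric statistics of dependent point processes usually assume that the statistic is a sum of localizing scores, that the input decorrelates quickly, and that the variance grows. We prove a central limit theorem in the plane, with a Wasserstein bound, which assumes no localization of the statistic. It is enough that the add-one costs are controlled and that the interaction between a square and its complement is at most proportional to the perimeter. The input must admit an exploration martingale with spatially local increments. Every stationary determinantal process with a continuous Hermitian kernel has this property, however slowly the kernel decays, and so do rarefied Gibbs processes. For the Ginibre process, and for every determinantal process with a translation invariant kernel, we deduce that the lengths of the shortest travelling salesman tour and of the Steiner minimal tree are asymptotically normal. We also prove that their variances are asymptotic to a strictly positive multiple of the area.
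\end{abstract}

\noindent\textit{Key words and phrases:} determinantal point process; Ginibre process; travelling salesman problem; Steiner tree; Wasserstein distance; martingale; Imry--Ma argument; variance lower bound.

\smallskip
\noindent\textit{AMS 2020 Subject Classification:} Primary 60F05; Secondary 60D05, 60G55, 90C27.

\section{Introduction and main results}

Let $\cP$ be a simple stationary point process on $\R^2$, observed in the square $\G:=[-\frac12\lambda^{1/2},\frac12\lambda^{1/2}]^2$. We study the normal approximation of
$$H_\lambda:=H(\cP\cap\G),$$
where $H$ is the value of a geometric optimization problem and the points of $\cP$ are dependent. The example to keep in mind is the length of the shortest closed tour through the points of the Ginibre process.

The limit theory of geometric statistics began with functionals of this kind. Beardwood, Halton and Hammersley \cite{BHH} proved a law of large numbers for the shortest tour through independent points, and Steele \cite{S81} extended it to subadditive Euclidean functionals. The order of the fluctuations of the planar tour was found in \cite{RT,Rhee}. Whether they are Gaussian is a classical question; see \cite{S97,Y98} for background. The central limit theory developed instead around \emph{stabilizing} functionals \cite{KL,PY}, for which the effect of a point is determined by nearby data. Optimal tours are not known to stabilize, since one new point may reroute the whole tour.

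For dependent input, qualitative central limit theorems were obtained by B{\l}aszczyszyn, Yogeshwaran and Yukich \cite{BYY19,BYY26}, and rates of convergence by Cong and Xia \cite{CX} and by Cong, Xia and Yukich \cite{CXY}. These results rest on three hypotheses: the statistic is a sum of scores with short-range approximations, the dependence in $\cP$ decays fast, and $\Var H_\lambda$ is bounded below by a power of $\lambda$.

In this paper we dispense with all three for shortest tours and Steiner trees on planar determinantal processes. Theorem~\ref{thm:tsp} shows that for the Ginibre process, and for every translation invariant kernel,
$$\frac{\Var H_\lambda}{\lambda}\to\sigma^2\in(0,\infty),\qquad \frac{H_\lambda-\E H_\lambda}{\sqrt{\Var H_\lambda}}\ \overset{d}{\longrightarrow}\ N(0,1).$$
This includes hyperuniform processes, whose number variance is $o(\lambda)$.

We derive this from a general theorem, which also covers Gibbs input and optimization problems on random geometric graphs of any density. The mechanism is as follows. In the plane, the perimeter $\ell$ of a square has the same order as the Gaussian fluctuations inside it. Suppose that distant data had an effect of order one on the martingale increments of $H_\lambda$ in the square. Then a change of measure of bounded cost, acting only on those increments, would shift the interaction between the square and its complement by an arbitrarily large multiple of $\ell$. The perimeter bound forbids this. The argument needs no product structure, which is why it applies to dependent input.

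\subsection{Terminology}

We write $|A|$ for the area of $A\subset\R^2$, $d(\cdot,\cdot)$ for Euclidean distance, and $\|X\|_p:=(\E|X|^p)^{1/p}$. All squares have sides parallel to the axes. For $\ell\in\N$, an \emph{$\ell$-block} is a square $B=\ell z+[0,\ell)^2$ with $z\in\Z^2$, and $x_B$ is its center. A \emph{cell} is a $1$-block. We let $\cB_\ell$ be the set of $\ell$-blocks contained in $\G$, and we always take $\lambda\ge1$.

\begin{defi}\label{def:H} (perimeter-order interactions)
A measurable, translation invariant function $H$ on finite subsets of $\R^2$ has perimeter-order interactions if there is a constant $b_0$ such that
\begin{equation}\label{addone}
|H(\cX\cup\{x\})-H(\cX)|\le b_0\,(1+d(x,\cX)),\qquad \cX\ne\emptyset,
\end{equation}
and such that, for every $\ell$-block $B$ and every $\cX$ which meets $B$,
\begin{equation}\label{perim}
\big|H(\cX)-H(\cX\cap B)-H\big((\cX\setminus B)\cup\{x_B\}\big)\big|\le b_0\,\ell .
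\end{equation}
\end{defi}

The condition on the input is stated in terms of a class of test functions. For a square $B$ and $x\in B$ put
$$r_B(x,\cX):=d(x,\cX\cap B)\wedge\diam(B).$$
Let $\cS$ be the class of measurable functions $f$ on finite subsets of $\G$ such that
$$|f(\cX\cup\{x\})-f(\cX)|\le 1+r_{\G}(x,\cX)\qquad\text{for all $x$ and $\cX$}.$$

Let $\cQ$ be a simple point process in $\G$ with $\|\card\cQ\|_4<\infty$. We identify $f$ with the random variable $f(\cQ)$. An \emph{exploration} of $\cQ$ is a filtration $(\cG_k)_{k\ge0}$, with $\cG_0$ trivial and $\cQ$ measurable with respect to $\cG_\infty$, in which each step $k\ge1$ is assigned to a deterministic cell meeting $\G$. If $U$ is a union of cells, we write $k\in U$ when the cell of step $k$ lies in $U$. For $X\in L^2(\cG_\infty)$ put
$$\Delta_kX:=\E(X|\cG_k)-\E(X|\cG_{k-1}),\qquad [X]_U^2:=\sum_{k\in U}\E(\Delta_kX)^2 .$$
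Thus $[X]_U^2$ is the part of $\Var X$ which is produced while $U$ is explored.

\begin{defi}\label{def:P} (local explorability)
Let $b_1<\infty$ and let $\varphi:[1,\infty)\to(0,\infty)$ be non-increasing with limit $0$. The process $\cQ$ is $(b_1,\varphi)$-explorable if it has an exploration for which the following hold.
\begin{description}
\item[(E1)] $\pr(\cQ\cap A=\emptyset)\le b_1|A|^{-2}$ for every square $A\subset\G$.
\item[(E2)] $\sum_Q m_Q\le b_1\lambda$, where the sum is over cells and $m_Q:=\sup_{f\in\cS}\E\big(\sum_{k\in Q}(\Delta_kf)^2\big)^2$.
\item[(E3)] Let $\ell\in\N$. For each $B\in\cB_\ell$, let $f_B\in\cS$ depend only on the points in $B$, and let $h_B\in\cS$ depend only on the points outside $B$. Then
$$\sum_{B\in\cB_\ell}\big([f_B]_{B^c}^2+[h_B]_B^2\big)\le\varphi(\ell)\,\lambda .$$
\end{description}
A stationary process $\cP$ is locally explorable with rate $\varphi$ if there is $b_1$ such that, for every $\lambda$, the law of $\cP\cap\G$ is a total variation limit of laws of $(b_1,\varphi)$-explorable processes.
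\end{defi}

\begin{re}
\begin{description}
\item[(i)] (no decay rate) The function $\varphi$ may tend to zero arbitrarily slowly. The dependence of the input across the boundary of a square may thus be of much larger order than the perimeter.
\item[(ii)] (no stabilization) Condition \eqref{addone} bounds the size of the add-one cost, but allows that cost to depend on the whole configuration. Condition \eqref{perim} does not by itself give a blocking argument: cutting $\G$ into $\ell$-blocks produces an error of order $\lambda/\ell$, which is never $o(\lambda^{1/2})$.
\end{description}
\end{re}

\subsection{A general quantitative CLT under local explorability}

Let $d_W(X,Y)$ be the supremum of $|\E g(X)-\E g(Y)|$ over $1$-Lipschitz functions $g$, and let $Z$ be a standard normal variable.

\begin{thm}\label{thm:main} (perimeter-order interactions imply a quantitative CLT)
Let $\cP$ be locally explorable with rate $\varphi$ and let $H$ have perimeter-order interactions.
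\begin{description}
\item[(a)] The limit $\sigma^2:=\lim_{\lambda\to\infty}\lambda^{-1}\Var H_\lambda$ exists in $[0,\infty)$, and $\lambda^{-1/2}(H_\lambda-\E H_\lambda)$ converges in distribution to $\sigma Z$.
\item[(b)] Put $\psi(\lambda):=\min\{\log\lambda,\,1/\varphi(\lambda^{1/4})\}$. If $\sigma>0$, then
$$d_W\Big(\frac{H_\lambda-\E H_\lambda}{\sqrt{\Var H_\lambda}},Z\Big)=O\big((\log\psi(\lambda))^{-1/6}\big)=o(1).$$
\end{description}
\end{thm}

\begin{re}
\begin{description}
\item[(i)] (the rate) If $\varphi(\ell)=O((\log\ell)^{-a})$ for some $a>0$, the bound is
\begin{equation}\label{loglog}
d_W\Big(\frac{H_\lambda-\E H_\lambda}{\sqrt{\Var H_\lambda}},Z\Big)=O\big((\log\log\lambda)^{-1/6}\big).
\end{equation}
This is far slower than the rates available for stabilizing scores, and we do not expect it to be sharp.
\item[(ii)] (the dimension) The proof needs the interaction across the boundary of a block to be at most of the order of the square root of its volume. It therefore says nothing about tours in dimension three or higher.
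\end{description}
\end{re}

\subsection{Corollaries}

By a \emph{stationary determinantal process} we mean a stationary point process on $\R^2$ with intensity $\mu>0$ and correlation functions $\rho_n(x_1,\dots,x_n)=\det[K(x_i,x_j)]_{i,j\le n}$. Here $K$ is a continuous Hermitian kernel whose integral operator satisfies $0\le K\le 1$. The kernel itself need not be translation invariant. For example, the Ginibre process has kernel $\pi^{-1}\exp(z\bar w-\frac12|z|^2-\frac12|w|^2)$. Stationarity of $\rho_2$ and the inequality $K^2\le K$ give
$$|K(x,y)|^2=\kappa(x-y)\qquad\text{for a function $\kappa$ with }\int_{\R^2}\kappa\le\mu .$$

\begin{cor}\label{cor:dpp} (determinantal input)
Every stationary determinantal process is locally explorable, with
$$\varphi(\ell)=C\gamma(\ell)^{1/2},\qquad \gamma(\ell):=\int_{\R^2}\kappa(x)\Big(1\wedge\frac{|x|}{\ell}\Big)dx .$$
Hence Theorem~\ref{thm:main} applies to it. If $\sigma>0$ and
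\begin{equation}\label{logdecay}
\int_{\R^2}\kappa(x)\log^a(2+|x|)\,dx<\infty\qquad\text{for some }a>0,
\end{equation}
then \eqref{loglog} holds.
\end{cor}

Our second class consists of processes built from independent data. Suppose that $\cP$ is a function of independent variables $(\omega_z)_{z\in\Z^2}$, and let $\cP^z$ be obtained by replacing $\omega_z$ with an independent copy.

\begin{cor}\label{cor:factor} (input generated by independent data)
Let $\cP$ be stationary. Assume that $\cP^z$ and $\cP$ agree outside a disc with center $z$ and random radius $R_z$. Assume also that for every $p\ge1$ we have $\sup_z\|R_z\|_p<\infty$, $\|\card(\cP\cap\Gamma_1)\|_p<\infty$ and $\pr(\cP\cap\G=\emptyset)=O(\lambda^{-p})$. Then $\cP$ is locally explorable with $\varphi(\ell)=C/\ell$. Hence Theorem~\ref{thm:main} applies, and \eqref{loglog} holds if $\sigma>0$.
\end{cor}

\begin{re} (Gibbs input) Corollary~\ref{cor:factor} covers the Mat\'ern cluster process and the Mat\'ern hard-core processes of types I and II. It also covers stationary Gibbs processes whose Papangelou intensity has range $\varrho$, is positive on the empty configuration, and is bounded by a constant smaller than $1/(\pi\varrho^2)$. For these one takes $\omega_z$ to be the free birth and death process over the cell at $z$, and uses the exponential tail of the width of the clan of ancestors \cite{FFG,SY}.
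\end{re}

\subsection{Comparison with the literature}

\noindent(i) (CLTs for dependent input) The paper \cite{CXY} gives nearly optimal rates in every dimension, with dependent marks, for scores having short-range approximations. Its general corollaries require the input to have exponential decay of dependence in total variation (EDD). For determinantal processes this is checked in \cite{CX} when the kernel decays doubly exponentially. For exponentially decaying kernels, \cite{CXY} treats sums of independent marks. The theorems of \cite{BYY19,BYY26} allow kernels decaying faster than every power, and \cite{PDL} treats statistics of finite range. None of these results applies to optimal tours. Our theorem complements them: we work in the plane, our rate is slow, and we do not know whether EDD implies local explorability.

\smallskip
\noindent(ii) (Euclidean optimization) We know of no published central limit theorem for the shortest tour or the Steiner minimal tree on a planar point process. Condition \eqref{perim} for tours comes from the patching argument of Karp \cite{Karp}; see also \cite{Y98}.

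\smallskip
\noindent(iii) (Origin of the ideas) Comparing the perimeter of a planar region with the fluctuations inside it is the argument of Imry and Ma \cite{IM}, made rigorous by Aizenman and Wehr \cite{AW} for spin systems with independent disorder. Quantitative forms with rates in powers of $\log\log$ appear in Chatterjee's central limit theorem for the random field Ising model \cite{Ch} and in Dario, Harel and Peled \cite{DHP}. Lemma~\ref{lem:key} is a version of this principle for an arbitrary exploration martingale. Martingale proofs of geometric central limit theorems go back to \cite{KL,PY}, and our factorization of characteristic functions follows Newman \cite{New}. That revealing a determinantal process site by site gives bounded martingale increments is due to Pemantle and Peres \cite{PP}. We add the spatial bound \eqref{leak}. Our variance lower bound uses Robertson's uncertainty inequality \cite{Rob}.

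\section{Auxiliary results and the proof of the main result}

We begin with three lemmas. In them $\cQ$ is a $(b_1,\varphi)$-explorable process in $\G$, $H$ has perimeter-order interactions, and $C$ denotes constants depending only on $b_1$ and $H$. We use two martingale inequalities from \cite{Bur}. The first is that $\E(\sum_kd_k)^4\le C\,\E(\sum_kd_k^2)^2$ for martingale differences $d_k$. The second is that, for nonnegative $Y_k$ and $1\le p<\infty$,
\begin{equation}\label{comp}
\Big\|\sum_k\E(Y_k|\cG_{k-1})\Big\|_p\le C_p\Big\|\sum_kY_k\Big\|_p .
\end{equation}

\begin{lma}\label{lem:mom} (moment bounds)
If $f\in\cS$ and $U$ is a union of $N$ cells, then
\begin{equation}\label{mom}
[f]_U^2\le(b_1\lambda N)^{1/2},\qquad \E\Big(\sum_{k\in U}\Delta_kf\Big)^4\le CN\sum_{Q\subset U}m_Q .
\end{equation}
In particular $\|f-\E f\|_4\le C\lambda^{1/2}$. Moreover $\|r_{\G}(x,\cQ)\|_2\le C$ for all $x\in\G$.
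\end{lma}

\begin{proof}
The bounds \eqref{mom} follow from (E2), the Cauchy--Schwarz inequality and the first martingale inequality above. For $t<\diam(\G)$, fix a square in $\G$ of side $t/2$ which contains $x$. It is empty if $r_{\G}(x,\cQ)>t$. By (E1), this has probability at most $Ct^{-4}$.
\end{proof}

For a block $B\subset\G$, let $\Lambda(B)$ be the set of centers of its cells, and let $\Lambda^\partial(B)$ be the set of centers of those of its cells which touch $\partial B$. Define
$$H^B(\cX):=H\big((\cX\cap B)\cup\Lambda^\partial(B)\big),\qquad D_B:=H-H^B .$$

\begin{lma}\label{lem:block} (oscillation of $D_B$ on sub-blocks)
The functions $H/C$ and $H^B/C$ belong to $\cS$. For every $\ell$-block $A\subset B$ there is a function $h_A$, depending only on the points outside $A$, such that $h_A/C\in\cS$ and
\begin{equation}\label{osc}
|D_B(\cX)-h_A(\cX)|\le C\ell+C\,r_{\G}(x_A,\cX).
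\end{equation}
\end{lma}

\begin{proof}
For $x\in B$, the distance from $x$ to $(\cX\cap B)\cup\Lambda^\partial(B)$ is at most $r_{\G}(x,\cX)+1$. Also $H(\{x\})-H(\emptyset)$ is a constant. So the first assertion follows from \eqref{addone}.

Put $h_A(\cX):=D_B((\cX\setminus A)\cup\Lambda(A))$. Replacing $\cX\cap A$ by $\Lambda(A)$ increases $r_{\G}(x,\cX)$ by at most $1$. Hence $h_A/C\in\cS$.

Suppose that $\cX$ meets $A$, and apply \eqref{perim} with the block $A$ to both terms of $D_B(\cX)$. The two terms describing the inside of $A$ are $H(\cX\cap A)$ and $H((\cX\cup\Lambda^\partial(B))\cap A)$. They differ by at most $C\ell$, by \eqref{addone}, because $\Lambda^\partial(B)\cap A$ is a possibly empty chain of at most $4\ell$ points with unit spacing. Hence $D_B(\cX)$ is within $C\ell$ of a function of $\cX\setminus A$. For general $\cX$, apply this to $\cX\cup\{x_A\}$ and to $(\cX\setminus A)\cup\Lambda(A)$, and then remove $x_A$ using the first assertion.
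\end{proof}

The next lemma is the heart of the proof. It says that, inside a large block, the martingale increments of $H$ are close to those of $H^B$.

\begin{lma}\label{lem:key} (the increments of $H$ are asymptotically local)
Let $J,s\in\N$ satisfy $\Theta:=\min\{J,1/\varphi(s)\}\ge e^8$, and put $\ell:=sJ^J$. Then
$$\sum_{B\in\cB_\ell}[D_B]_B^2\le C\lambda\,(\log\Theta)^{-1/3}.$$
\end{lma}

\begin{proof}
Put $\theta:=(\frac18\log\Theta)^{1/3}\ge1$. In this proof we only consider steps, cells and blocks which lie in some $B\in\cB_\ell$. For $k\in B$ write $d_k:=\Delta_kD_B$.

\smallskip
\noindent\emph{Step (i). Truncation.} Let
$$c_k:=\E\big(d_k^2\one\{d_k^2\le\theta\}\,\big|\,\cG_{k-1}\big).$$
For a cell $Q$ and $k\in Q$, let $\iota_k$ be the indicator of the event $\sum_{i\le k,\,i\in Q}c_i\le\theta$, which belongs to $\cG_{k-1}$. Define
$$w_k:=\iota_k\Big(d_k\one\{d_k^2\le\theta\}-\E\big(d_k\one\{d_k^2\le\theta\}\,\big|\,\cG_{k-1}\big)\Big),\qquad v_Q:=\sum_{k\in Q}\iota_kc_k\in[0,\theta].$$
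The $w_k$ are martingale differences satisfying
\begin{equation}\label{wk}
|w_k|\le2\theta^{1/2},\qquad \E(w_k^2|\cG_{k-1})\le\iota_kc_k=\E(w_kd_k|\cG_{k-1}).
\end{equation}
By \eqref{comp},
$$\E\sum_{k\in Q}d_k^2-\E v_Q\le\theta^{-1}\E\sum_{k\in Q}d_k^4+\theta^{-1}\E\Big(\sum_{k\in Q}c_k\Big)^2\le C\theta^{-1}m_Q .$$
In view of (E2), it is enough to prove that
\begin{equation}\label{goal}
\sum_Q\E v_Q\le C\lambda/\theta .
\end{equation}

\noindent\emph{Step (ii). Choice of a scale.} For $0\le j\le J$, let $A_j(Q)$ be the $sJ^j$-block containing $Q$. The sets $A_j(Q)\setminus A_{j-1}(Q)$, $1\le j\le J$, are disjoint, and $\Var v_Q\le\theta^2$. So there is $j\ge1$ with
$$\sum_Q[v_Q]^2_{A_j(Q)\setminus A_{j-1}(Q)}\le\theta^2\lambda/J .$$
Fix this $j$ and put $a:=sJ^j$. For any block $A$ let $V_A:=|A|^{-1}\sum_{Q\subset A}v_Q$. An $a$-block $A$ consists of $J^2$ blocks $A'$ of side $a/J$, and for $k\in A'$ we have
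$$\Delta_kV_A=J^{-2}\Delta_kV_{A'}+a^{-2}\sum_{Q\subset A\setminus A'}\Delta_kv_Q .$$
Square this, apply the Cauchy--Schwarz inequality to the last sum, and sum over $k\in A$. Since $\Var V_{A'}\le\theta^2$, we get
$$[V_A]_A^2\le2\theta^2J^{-2}+2a^{-2}\sum_{Q\subset A}[v_Q]^2_{A\setminus A_{j-1}(Q)} .$$
Summing over the $a$-blocks gives
\begin{equation}\label{flat}
\sum_Aa^2[V_A]_A^2\le4\theta^2\lambda/J .
\end{equation}

\noindent\emph{Step (iii). A change of measure.} For an $a$-block $A\subset B$ put
$$\mathcal E_n:=\prod_{k\le n,\ k\in A}\Big(1+\frac{\theta w_k}{a}\Big).$$
Since $a\ge J\ge e^{8\theta^3}$, this is a positive martingale with mean one. By \eqref{wk}, the process $\mathcal E_n^2\exp(-\theta^2a^{-2}\sum_{k\le n,\,k\in A}\iota_kc_k)$ is a supermartingale, and the sum in the exponent is at most $\theta a^2$. So $\mathcal E_n$ converges in $L^2$ to a limit $\mathcal E$ with $\|\mathcal E\|_2\le e^{\theta^3}=\Theta^{1/8}$. As $\Delta_k\mathcal E=0$ for $k\notin A$,
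\begin{equation}\label{tilt}
|\Cov(\mathcal E,X)|\le\Theta^{1/8}[X]_A\qquad\text{for all }X\in L^2(\cG_\infty).
\end{equation}

We estimate $\Cov(\mathcal E,D_B)$ in two ways. First, by \eqref{wk}, the $\cG_{k-1}$-measurability of $\iota_kc_k$, and \eqref{tilt},
$$\Cov(\mathcal E,D_B)=\frac\theta a\sum_{k\in A}\E(\mathcal E_{k-1}\iota_kc_k)=\theta a\,\E(\mathcal EV_A)\ge\theta a\big(\E V_A-\Theta^{1/8}[V_A]_A\big).$$
Second, by \eqref{osc}, \eqref{tilt}, Lemma~\ref{lem:mom} and $\E\mathcal E=1$,
$$\Cov(\mathcal E,D_B)\le\Cov(\mathcal E,h_A)+\E\big((\mathcal E+1)|D_B-h_A|\big)\le\Theta^{1/8}[h_A]_A+Ca+C\Theta^{1/8}.$$
The constant in front of $a$ does not depend on $\theta$. Comparing the two bounds, we obtain
$$\E V_A\le\frac C\theta+\Theta^{1/8}\Big([V_A]_A+\frac{[h_A]_A+C}{a}\Big).$$

\noindent\emph{Step (iv). Conclusion.} Multiply the last inequality by $a^2$ and sum over $A$. The Cauchy--Schwarz inequality, \eqref{flat} and (E3) give
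$$\sum_Q\E v_Q\le C\lambda\Big(\frac1\theta+\Theta^{1/8}\big(\theta J^{-1/2}+\varphi(s)^{1/2}+J^{-1}\big)\Big)\le C\lambda\Big(\frac1\theta+\theta\,\Theta^{-3/8}\Big).$$
Since $\Theta=e^{8\theta^3}$, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first consider a $(b_1,\varphi)$-explorable process $\cQ$. Let $J,s,\Theta,\ell$ be as in Lemma~\ref{lem:key}, and suppose that $m:=\lambda^{1/2}/\ell\ge1$. For $B\in\cB_\ell$ put
$$S:=\frac{H-\E H}{\lambda^{1/2}},\qquad S_B:=\frac{H^B-\E H^B}{\lambda^{1/2}},\qquad T_B:=\sum_{k\in B}\Delta_kS_B,\qquad T:=\sum_BT_B .$$
There are at most $m^2$ blocks, and the $T_B$ are orthogonal. At most $C\lambda/m$ cells meet $\G$ and lie in no block. So Lemma~\ref{lem:key}, \eqref{mom} and (E3) give
\begin{equation}\label{ST}
\|S-T\|_2\le C\big((\log\Theta)^{-1/6}+m^{-1/4}\big),\qquad\sum_B\|S_B-T_B\|_2^2\le C\varphi(\ell).
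\end{equation}
Since $\|S\|_2\le C$ and $\Var S_B=\|T_B\|_2^2+\|S_B-T_B\|_2^2$, it follows that
\begin{equation}\label{varadd}
\Big|\Var H-\sum_B\Var H^B\Big|\le C\lambda\big((\log\Theta)^{-1/6}+m^{-1/4}\big).
\end{equation}

Now keep $\lambda$ fixed and let $\cQ$ tend to $\cP\cap\G$ in total variation. By the fourth moment bound in Lemma~\ref{lem:mom}, the laws of $H$ and $H^B$ converge in $d_W$, and their means and variances converge. Thus \eqref{varadd} also holds for $\cP\cap\G$. For this process $\Var H^B$ depends only on $\ell$, by stationarity. Letting $\lambda\to\infty$ with $J$ and $s$ fixed, we see that the upper and lower limits of $\lambda^{-1}\Var H_\lambda$ are finite and differ by at most $C(\log\Theta)^{-1/6}$. As $\Theta$ can be taken arbitrarily large, $\sigma^2$ exists. If $\sigma=0$, this proves (a). If $\sigma>0$, then (a) follows from (b), which we prove next.

Write $\psi=\psi(\lambda)$ and choose
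$$J:=\lfloor\psi^{1/2}\rfloor,\qquad s:=\lfloor\lambda^{1/2}\psi^{-1/8}J^{-J}\rfloor .$$
Since $\psi\le\log\lambda$, for large $\lambda$ we have $s\ge\lambda^{1/4}$. Hence $\varphi(\ell)\le\varphi(s)\le1/\psi$, $\Theta=J$ and $\psi^{1/8}\le m\le2\psi^{1/8}$. By the preceding paragraph, it is enough to prove the bound in (b) uniformly over explorable processes $\cQ$ with $\Var S\ge\sigma^2/2$.

Order the blocks. For $t\in\R$ and a block $B$, put $f:=e^{itS_B}$ and $h:=\exp(it\sum_{B'<B}S_{B'})$. Adding a point changes at most one of the $S_{B'}$. So the real and imaginary parts of $f$ and $h$ lie in $C|t|\lambda^{-1/2}\cS$. By (E3) and Lemma~\ref{lem:mom},
$$|\E(fh)-\E f\,\E h|\le[f]_B[h]_B+[f]_{B^c}[h]_{B^c}\le Ct^2\varphi(\ell)^{1/2}.$$
Also $\sum_B\|S_B-T_B\|_2\le Cm\varphi(\ell)^{1/2}$ by \eqref{ST}. Summing over the blocks, we find that
$$\Big|\E e^{itT}-\prod_B\E e^{itT_B}\Big|\le C(|t|+t^2)\,m^2\varphi(\ell)^{1/2}.$$
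By \eqref{mom} and (E2), $\sum_B\E T_B^4\le C/m^2$, and hence $\sum_B\E|T_B|^3\le C/m$. Comparing each factor of the product with a Gaussian characteristic function gives
$$\big|\E e^{itT}-e^{-t^2\Var T/2}\big|\le C(|t|+|t|^3)\,\psi^{-1/8}.$$

For large $\lambda$, \eqref{ST} shows that $\Var T$ is bounded away from $0$ and $\infty$. Esseen's smoothing inequality on $|t|\le\psi^{1/32}$ then bounds the Kolmogorov distance between $T$ and $\|T\|_2Z$ by $O(\psi^{-1/32})$. By Chebyshev's inequality, their Wasserstein distance is $O(\psi^{-1/64})$. Therefore
$$d_W(S,\|S\|_2Z)\le2\|S-T\|_2+O(\psi^{-1/64})=O\big((\log\psi)^{-1/6}\big),$$
and (b) follows on dividing by $\|S\|_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dpp}]
In this proof the constants $C,c>0$ depend only on $\mu$.

\smallskip
\noindent\emph{Step (i). Discretization.} Cut $\G$ along the grid $2^{-n}\Z^2$, and call the pieces of positive area \emph{sites}. Let $K_n$ be obtained by averaging $K$ over products of sites. It is a compression of $K$, so $0\le K_n\le1$. Let $\cQ$ be the determinantal process on $\G$ with kernel $K_n$. It has at most one point in each site. Its occupation variables $\eta_k$ form a determinantal process on the finite set of sites, and given these variables the points are independent and uniform in their sites.

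We have $K_n\to K$ uniformly on $\G^2$, and the correlation functions of order $i$ are at most $\mu^i$. So the inclusion--exclusion series for the Janossy densities converge pointwise. By Scheff\'e's lemma, $\cQ$ tends to $\cP\cap\G$ in total variation. It remains to check (E1)--(E3) for $\cQ$, when $n$ is so large that $K_n(x,x)\ge\mu/2$ on $\G$.

Write $N_A:=\card(\cQ\cap A)$. From $\E u^{N_A}=\det(1-(1-u)\one_AK_n\one_A)$ we get
\begin{equation}\label{holes}
\pr(N_A\le1)\le2\,\E\,2^{-N_A}\le2e^{-\mu|A|/4},
\end{equation}
which gives (E1). The same formula and Fischer's determinant inequality show that, for disjoint $A$ and $A'$, the events $\{N_A=0\}$ and $\{N_{A'}=0\}$ are negatively correlated.

\smallskip
\noindent\emph{Step (ii). The exploration.} Order the sites arbitrarily. Step $k$ reveals the content of site $k$, and is assigned to the cell containing that site. Let $\cQ^k$ be $\cQ$ with site $k$ emptied. Put $p_k:=\E(\eta_k|\cG_{k-1})$, $q_k:=p_k(1-p_k)$ and
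\begin{align*}
\alpha_k(f)&:=\E\big(f(\cQ)-f(\cQ^k)\,\big|\,\cG_k\big),\\
\beta_k(f)&:=\E\big(f(\cQ^k)\,\big|\,\cG_{k-1},\eta_k=1\big)-\E\big(f(\cQ^k)\,\big|\,\cG_{k-1},\eta_k=0\big),
\end{align*}
with $\beta_k(f):=0$ if $q_k=0$. Then
\begin{equation}\label{split}
\Delta_kf=(\eta_k-p_k)\beta_k(f)+\alpha_k(f)-\E(\alpha_k(f)|\cG_{k-1}).
\end{equation}

We use two facts about a determinantal process on a finite set whose kernel is Hermitian with spectrum in $[0,1]$; see \cite[Sections 6 and 8]{Lyons}. Conditioning on some of the occupation variables gives a process of the same kind on the remaining sites. Moreover, increasing functions of disjoint sets of occupation variables are negatively correlated.

Say that $M$ \emph{dominates} $f$ if $M+f$ and $M-f$ are both non-decreasing under the addition of points. In that case the two facts give
\begin{equation}\label{dom}
|\alpha_k(f)|\le\alpha_k(M),\qquad|\beta_k(f)|\le-\beta_k(M).
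\end{equation}
If $K'$ is the conditional kernel given $\cG_{k-1}$, then $(K')^2\le K'$. So when $q_k>0$,
\begin{equation}\label{cover}
-\beta_k(N_{\G})=q_k^{-1}\sum_{i>k}|K'(k,i)|^2\le1 .
\end{equation}

Let $B\in\cB_\ell$ and $k\in B$. Then
$$\Delta_kN_B=(\eta_k-p_k)(1+\beta_k(N_B)),\qquad\Delta_kN_{B^c}=(\eta_k-p_k)\beta_k(N_{B^c}),$$
and $1+\beta_k(N_B)\ge-\beta_k(N_{B^c})\ge0$ by \eqref{dom} and \eqref{cover}. Hence $-\E(\Delta_kN_B\,\Delta_kN_{B^c})\ge\E(q_k\beta_k(N_{B^c})^2)$. For $k\in B^c$ the same holds with $B$ and $B^c$ exchanged. Summing over $k$,
\begin{equation}\label{leak}
\sum_{k\in B}\E\big(q_k\beta_k(N_{B^c})^2\big)+\sum_{k\in B^c}\E\big(q_k\beta_k(N_B)^2\big)\le-\Cov(N_B,N_{B^c})\le2\ell^2\gamma(\ell).
\end{equation}
The last step uses $-\Cov(N_B,N_{B^c})=\int_B\int_{\G\setminus B}|K_n|^2\le\int_B\int_{B^c}|K|^2$, which follows from Jensen's inequality.

\smallskip
\noindent\emph{Step (iii). Large holes.} Let $B$ be either $\G$ or a block in $\G$, and let $R\in\N$. Let $I$ run over the squares in the successive dyadic subdivisions of $B$, and let $s_I$ be the side of $I$. Put
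$$M_{B,R}(\cX):=3\sum_{I:\ s_I\ge R/3}s_I\,\one\{\cX\cap I\ne\emptyset\}.$$
If $r:=r_B(x,\cX)>R$, then $x$ lies in a square $I$ with diameter in $[r/2,r)$. This square contains no point of $\cX$, and $s_I\ge r/3$. Therefore, for all $x\in B$ and all $\cX$,
\begin{equation}\label{Mdom}
1+r_B(x,\cX)\le2R+M_{B,R}(\cX\cup\{x\})-M_{B,R}(\cX).
\end{equation}
The indicators in one generation are negatively correlated. So \eqref{holes} and Minkowski's inequality over the generations give $\Var M_{B,R}\le C|B|e^{-cR^2}$. Removing a point changes $M_{B,R}$ by at most $6s_I$, where $I$ is the largest square in the sum in which that point is alone. Hence, by \eqref{holes} again,
$$\sum_k\E\alpha_k(M_{B,R})^2\le36\sum_{I:\ s_I\ge R/3}s_I^2\,\pr(N_I=1)\le C|B|e^{-cR^2}.$$
Combining these two bounds with \eqref{split}, we get
\begin{equation}\label{Msmall}
\sum_k\E\big(q_k\beta_k(M_{B,R})^2+\alpha_k(M_{B,R})^2\big)\le C|B|e^{-cR^2}.
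\end{equation}

\noindent\emph{Step (iv). Proof of (E2).} By \eqref{Mdom}, every $f\in\cS$ is dominated by $2RN_{\G}+M_{\G,R}$. So \eqref{dom} and \eqref{cover} give
$$|\beta_k(f)|\le\beta_k^*:=\inf_R\big(2R+|\beta_k(M_{\G,R})|\big),\qquad|\alpha_k(f)|\le\alpha_k^*:=\inf_R\big(2R\eta_k+\alpha_k(M_{\G,R})\big).$$
By \eqref{Msmall}, both $\sum_k\E(q_k\one\{\beta_k^*\ge4R\})$ and $\sum_k\pr(\alpha_k^*\ge4R)$ are at most $C\lambda e^{-cR^2}$. Also $\sum_k\E p_k\le\mu\lambda$, and $\alpha_k^*=0$ when $\eta_k=0$. It follows that
$$\sum_k\E\big((\eta_k-p_k)^2(\beta_k^*)^8+\eta_k(\alpha_k^*)^8\big)\le C\lambda .$$
For $u_k\ge0$, H\"older's inequality gives $(\sum u_ky_k^2)^2\le(\sum u_k)^3+\sum u_ky_k^8$. Apply this to the steps in a cell $Q$, with $(u_k,y_k)$ equal to $((\eta_k-p_k)^2,\beta_k^*)$ and to $(\eta_k,\alpha_k^*)$. In both cases $u_k\le\eta_k+p_k$, so $\E(\sum_{k\in Q}u_k)^3\le C\,\E N_Q^3\le C$ by \eqref{comp}. Summing over $Q$ bounds the contribution to (E2) of the first two terms of \eqref{split} by $C\lambda$. The third term is reduced to the second by Jensen's inequality and \eqref{comp}.

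\smallskip
\noindent\emph{Step (v). Proof of (E3).} The function $h_B$ is dominated by $2RN_{B^c}+M_{\G,R}$, and $\alpha_k(h_B)=0$ for $k\in B$. The add-one cost of $f_B$ at $x\in B$ is at most $1+r_B(x,\cX)$ in absolute value, because points may be placed just outside $B$ without changing $f_B$. So $f_B$ is dominated by $2RN_B+M_{B,R}$, and $\alpha_k(f_B)=0$ for $k\in B^c$. By \eqref{split}, \eqref{dom}, \eqref{leak} and \eqref{Msmall},
$$\sum_{B\in\cB_\ell}\big([f_B]_{B^c}^2+[h_B]_B^2\big)\le C\big(R^2\gamma(\ell)+e^{-cR^2}\big)\lambda .$$
The choice $R=\lceil\gamma(\ell)^{-1/4}\rceil$ gives (E3) with $\varphi=C\gamma^{1/2}$. This tends to zero by dominated convergence. Under \eqref{logdecay}, splitting the integral at $|x|=\ell^{1/2}$ gives $\gamma(\ell)=O((\log\ell)^{-a})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
Condition (E1) is assumed. Reveal the variables $\omega_z$ one at a time. Assign the step revealing $\omega_z$ to the cell $Q(z)$ which, among those meeting $\G$, has its center nearest to that of $z+[0,1)^2$. Write $\Delta_z$ for the corresponding increment.

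Let $O_z$ be the disc with center $z$ and radius $R_z$. Let $N_z$ count the points of $\cP\cup\cP^z$ in $O_z$, and let $r_z$ be the supremum of $r_{\G}(x,\cP\setminus O_z)$ over $x\in\G\cap O_z$. Suppose that $f\in\cS$ depends only on the points in a set $U\subset\G$. Passing from $\cP$ to $\cP^z$ one point at a time gives
$$|f(\cP\cap\G)-f(\cP^z\cap\G)|\le N_z(1+r_z)\,\one\{R_z\ge d(z,U)\}.$$
For $t<\diam(\G)$, fix a square in $\G$ of side $t/10$, all of whose points are at distance between $t/10$ and $t/2$ from the point of $\G$ nearest to $z$. If $r_z>t$, then either $R_z\ge t/50$ or this square is empty. So all moments of $r_z$, like those of $N_z$, are bounded uniformly in $z$ and $\lambda$. By the inequalities of Jensen and H\"older,
$$\|\Delta_zf\|_4^2\le C(1+d(z,U))^{-20}\le C(1+d(z,\G))^{-10}(1+d(Q(z),U))^{-10}.$$
Summing over the $z$ assigned to a cell $Q$, we get $\|\sum_{k\in Q}(\Delta_kf)^2\|_2\le C(1+d(Q,U))^{-10}$. The choice $U=\G$ gives (E2). The choices $U=B$ and $U=\G\setminus B$ give $[f_B]^2_{B^c}+[h_B]_B^2\le C\ell$, and hence (E3).
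\end{proof}

\section{Applications}

We treat two families of optimization problems. For the first we also prove that the limiting variance is positive.

\subsection{Shortest tours and Steiner trees}

A \emph{network} on $\cX$ is a finite connected multigraph, drawn in the plane with straight edges, whose vertex set contains $\cX$. The length $H^{\rm ST}(\cX)$ of the Steiner minimal tree is the least length of a network on $\cX$. The length $H^{\rm TSP}(\cX)$ of the shortest closed tour is the least length of a network on $\cX$ with all degrees even, by Euler's theorem and the triangle inequality. Both vanish when $\card\cX\le1$. In this subsection $H$ is either of the two.

\begin{thm}\label{thm:tsp} (normal approximation for tours and Steiner trees on determinantal input)
Let $\cP$ be a stationary determinantal process whose correlation functions are strictly positive at distinct points. Then $\lambda^{-1}\Var H_\lambda\to\sigma^2\in(0,\infty)$ and
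$$d_W\Big(\frac{H_\lambda-\E H_\lambda}{\sqrt{\Var H_\lambda}},Z\Big)\longrightarrow0 .$$
Under \eqref{logdecay} this distance is $O((\log\log\lambda)^{-1/6})$.
\end{thm}

\begin{re}
\begin{description}
\item[(i)] (the positivity assumption) It holds for every translation invariant kernel $K(x,y)=\int e^{2\pi i(x-y)\cdot t}\hat K(t)\,dt$ with $0\le\hat K\le1$ and $0<\int\hat K<\infty$, because a nonzero exponential sum vanishes only on a null set. It holds for the Ginibre kernel by polynomial interpolation.
\item[(ii)] (other input) By Lemma~\ref{lem:patch}, Theorem~\ref{thm:main} also applies to $H$ on the processes of Corollary~\ref{cor:factor}. For these we do not address whether $\sigma>0$.
\end{description}
\end{re}

\begin{lma}\label{lem:patch} (patching)
The functional $H$ has perimeter-order interactions. Moving one point by a vector $v$ changes $H$ by at most $2|v|$.
\end{lma}

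\begin{proof}
The functional is monotone in $\cX$, and a new point can be attached by a doubled segment. This gives \eqref{addone} and the last assertion.

For \eqref{perim}, join optimal networks on $\cX\cap B$ and on $(\cX\setminus B)\cup\{x_B\}$ by a doubled segment. This gives one of the two inequalities. For the other, take an optimal network on $\cX$. If it misses $\partial B$, then $\cX\subset B$ and there is nothing to prove. Otherwise cut it along $\partial B$, and add a copy of $\partial B$ to the inner part and another to the outer part. Both become connected. In the case of tours, the vertices of odd degree in each part lie on $\partial B$ and are even in number, so doubling suitable arcs of $\partial B$ makes all degrees even. Finally attach $x_B$ to the outer part by a doubled segment. The total added length is at most $17\ell$.
\end{proof}

It remains to bound the variance from below. The usual method changes the configuration in many conditionally independent patches, and a determinantal process has no such patches. We first exhibit a small local motion which shortens the network whatever the rest of the configuration is. We then show that such a motion forces the variance to be large.

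Fix $q:=1000$ and $n:=q^2$. Let $y_1,\dots,y_n$ form a square grid of spacing $1/q$ in $[-\frac12,\frac12]^2$. For $0<\eps\le\delta\le1/n$, let $U_i$ be the disc with center $y_i$ and radius $\delta$, and put $v_i:=-\eps y_i$. Let $W:=(-2,2)^2$.

\begin{lma}\label{lem:gadget} (contracting a cluster)
Suppose that $\cX\cap W=\{x_1,\dots,x_n\}$ with $x_i\in U_i$. Then replacing every $x_i$ by $x_i+v_i$ decreases $H(\cX)$ by at least $\eps$.
\end{lma}

\begin{proof}
Take an optimal network. Its length in the annulus $\{1<|x|_\infty<2\}$ is at most $50$. Indeed, this part can be replaced by the two boundary squares and a doubled segment between them, with arcs doubled as in the previous proof. By the coarea formula there is $r\in(1,2)$ such that $\{|x|_\infty=r\}$ contains no vertex and is crossed at most $50$ times.

The discs of radius $1/(4q)$ about the $x_i$ are disjoint, and the network has length at least $1/(4q)$ in each. So its length in $\{|x|_\infty<r\}$ is at least $q/4$. Contract this part by the factor $1-\eps$, and repair each crossing with a segment of length at most $3\eps$. Then move each point from $(1-\eps)x_i$ to $x_i+v_i$, which costs at most $2n\eps\delta\le2\eps$ in total. The net gain is at least $(250-150-2)\eps$.
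\end{proof}

For $v\in\R^2$ put $\omega(v):=(2-2\kappa(v)^{1/2}/\mu)^{1/2}$. Since $K$ is continuous, $\omega(v)\to0$ as $v\to0$. Write $\cP_\lambda:=\cP\cap\G$, and let $\cP_\lambda^{x,v}$ be $\cP_\lambda$ with the point $x$ moved to $x+v$.

\begin{lma}\label{lem:unc} (moving one point of a determinantal process)
Let $U$ be a Borel set with $U^+:=U\cup(U+v)\subset\G$.
\begin{description}
\item[(a)] If $g$ is measurable and $|g|\le1$, then
$$\Big|\E\sum_{x\in\cP\cap U}g(x+v,\cP_\lambda\setminus\{x\})-\E\sum_{x\in\cP\cap(U+v)}g(x,\cP_\lambda\setminus\{x\})\Big|\le2\mu|U|\,\omega(v).$$
\item[(b)] If $\phi$ is measurable with values in $\{0,1\}$, then
$$\Big|\E\sum_{x\in\cP\cap U}\phi(x,\cP_\lambda\setminus U^+)\big(H(\cP_\lambda^{x,v})-H(\cP_\lambda)\big)\Big|\le2(\mu\lambda\Var H_\lambda)^{1/2}+2\mu|U|\,|v|\,\omega(v).$$
\end{description}
\end{lma}

\begin{proof}
We use the following description of $\cP_\lambda$ \cite[Theorem 4.5.3]{HKPV}. Select each eigenfunction of $K$ on $L^2(\G)$ independently, with probability equal to its eigenvalue. Given the selected functions $e_1,\dots,e_N$, there are $N$ points. Listed in random order, they have density $|\Psi|^2$, where $\Psi:=(N!)^{-1/2}\det[e_i(x_j)]$. We call such a function of an orthonormal family a Slater determinant. Averaging over the selection gives $\E N=\mu\lambda$ and, by Mercer's theorem,
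$$\E\,N\int\Psi(x,\mathbf y)\overline{\Psi(x',\mathbf y)}\,d\mathbf y=K(x,x'),$$
where $\mathbf y$ ranges over $\G^{N-1}$. Choose $\zeta(x)$ of modulus one with $\zeta(x)K(x+v,x)\ge0$. Then
\begin{equation}\label{L2cont}
\E\,N\int|\zeta(x)\Psi(x+v,\mathbf y)-\Psi(x,\mathbf y)|^2\,d\mathbf y=\mu\,\omega(v)^2,\qquad x\in U .
\end{equation}
The left side of (a) is at most $\E\,N\int_U\int\big||\Psi(x+v,\mathbf y)|^2-|\Psi(x,\mathbf y)|^2\big|\,d\mathbf y\,dx$. So (a) follows from \eqref{L2cont} and the Cauchy--Schwarz inequality.

For (b), fix the selection. Let $F$ be the operator of multiplication by $H-\E H_\lambda$ on $L^2(\G^N)$, and define
$$(\mathsf A\Phi)(\mathbf x):=\sum_{j:\,x_j\in U}\phi(x_j,\mathbf x\setminus U^+)\,\zeta(x_j)\,\Phi(x_1,\dots,x_j+v,\dots,x_N).$$
With an inner product which is linear in its second argument,
$$\langle\Psi,(\mathsf AF-F\mathsf A)\Psi\rangle=N\int_U\!\int\phi(x,\mathbf y\setminus U^+)\,\overline{\Psi(x,\mathbf y)}\,\zeta(x)\Psi(x+v,\mathbf y)\big(H(x+v,\mathbf y)-H(x,\mathbf y)\big)d\mathbf y\,dx .$$
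If we replace $\zeta(x)\Psi(x+v,\mathbf y)$ by $\Psi(x,\mathbf y)$ and average over the selection, we obtain the expectation in (b). By \eqref{L2cont} and Lemma~\ref{lem:patch}, the replacement costs at most $2\mu|U||v|\omega(v)$. Since $\E\|F\Psi\|^2=\Var H_\lambda$, it remains to show that
\begin{equation}\label{robertson}
|\langle\mathsf A^*\Psi,F\Psi\rangle-\langle F\Psi,\mathsf A\Psi\rangle|\le2N^{1/2}\|\Psi\|\,\|F\Psi\| .
\end{equation}

Fix which coordinates lie outside $U^+$, and fix their values. Both $\mathsf A$ and $F$ preserve these fibers, so by the Cauchy--Schwarz inequality it is enough to prove \eqref{robertson} on each fiber. There, row operations in the determinant show that $\Psi$ is a multiple of the Slater determinant of an orthonormal family $e_1',\dots,e_{N'}'$ in $L^2(U^+)$, with $N'\le N$. Moreover $\mathsf A$ is the sum, over the $N'$ free coordinates, of a single contraction $A$ of $L^2(U^+)$ acting in that coordinate.

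Thus $\mathsf A\Psi$ is the sum over $j$ of the determinants in which $e_j'$ is replaced by $Ae_j'$. Split each $Ae_j'$ into its components in the span of the family and orthogonal to that span. The former components contribute $\tau\Psi$, where $\tau:=\sum_j\langle e_j',Ae_j'\rangle$. The latter contribute $N'$ mutually orthogonal terms, each of norm at most $\|\Psi\|$. Hence $\|\mathsf A\Psi-\tau\Psi\|\le N^{1/2}\|\Psi\|$, and likewise $\|\mathsf A^*\Psi-\bar\tau\Psi\|\le N^{1/2}\|\Psi\|$. The terms involving $\tau$ cancel on the left side of \eqref{robertson}, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
By Corollary~\ref{cor:dpp} and Lemma~\ref{lem:patch}, we need only show that $\sigma>0$. Since $H$ is homogeneous, we may dilate $\cP$ and assume that $\mu|W|\le1/2$. The constants $C,c>0$ below do not depend on $\eps$, $\delta$ or $\lambda$. Put $\omega_\eps:=\max_i\omega(v_i)$.

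For large $\lambda$, place between $c\lambda$ and $\lambda$ disjoint translates of $W$ in $\G$, each with its own copy of the discs $U_i$. Fix one of them, and still call it $W$. For $0\le i\le n$, let $G_i$ be the event that $\cP\cap W$ consists of one point in each disc $U_j+v_j$ with $j\le i$, and one point in each disc $U_j$ with $j>i$. Let $\nu_i$ be the restriction of the law of $\cP_\lambda$ to $G_i$. Let $\pi_i:G_{i-1}\to G_i$ translate the point in $U_i$ by $v_i$.

The reduced Palm processes of $\cP$ have intensity at most $\mu$, so they leave $W$ empty with probability at least $1/2$. Since $\rho_n$ is continuous and positive at $(y_1,\dots,y_n)$, for small $\delta$ we have
$$\pr(G_0)\ge\frac12\int_{U_1\times\dots\times U_n}\rho_n\ge c\,\delta^{2n}.$$
By Lemma~\ref{lem:unc}(a), the image of $\nu_{i-1}$ under $\pi_i$ is within $C\omega_\eps$ of $\nu_i$ in total variation. Also $|H-H\circ\pi_i|\le2\eps$. So Lemma~\ref{lem:gadget} and a telescoping sum give
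\begin{equation}\label{tele}
c\,\eps\delta^{2n}\le\int(H-H\circ\pi_n\circ\dots\circ\pi_1)\,d\nu_0\le\sum_{i=1}^n\int(H-H\circ\pi_i)\,d\nu_{i-1}+C\eps\,\omega_\eps .
\end{equation}

For fixed $i$, apply Lemma~\ref{lem:unc}(b) with $v=v_i$ and with $U$ the union of all the copies of $U_i$. Let $\phi(x,\cdot)$ be the indicator of the following event: in the translate of $W$ containing $x$, the configuration outside $U^+$ consists of one point in each of the $n-1$ discs other than $U_i$ which are prescribed by $G_{i-1}$. Up to sign, the expectation in the lemma is the sum over the translates of $\int(H-H\circ\pi_i)\,d\nu_{i-1}$, plus the terms in which a translate has at least two points in $U^+$. Since $\rho_{n+1}\le\mu^{n+1}$, those terms contribute at most $C\eps\delta^{2n+2}\lambda$.

Summing \eqref{tele} over the translates, we therefore obtain
$$c\,\eps\delta^{2n}\lambda\le2n(\mu\lambda\Var H_\lambda)^{1/2}+C\eps\big(\omega_\eps+\delta^{2n+2}\big)\lambda .$$
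Choose first $\delta$ and then $\eps$ so small that the last term is at most half of the left side. Then $\lambda^{-1}\Var H_\lambda$ is bounded away from zero for large $\lambda$, so $\sigma>0$.
\end{proof}

\subsection{Random geometric graphs of arbitrary density}

Fix $r>0$, and join two points of $\cX$ when their distance is at most $r$. The \emph{independence number} of this graph is the largest size of a set of pairwise non-adjacent vertices. The \emph{domination number} is the least size of a set of vertices such that every other vertex has a neighbor in the set. Laws of large numbers for both, with independent input, are proved in \cite{MP}. When the graph percolates, neither is known to stabilize.

\begin{thm} (normal approximation for independence and domination numbers)
Let $\cP$ be a stationary determinantal process or a process as in Corollary~\ref{cor:factor}. For every $r>0$, the conclusions of Theorem~\ref{thm:main} hold for the independence number and for the domination number.
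\end{thm}

\begin{proof}
We check Definition~\ref{def:H}, with constants depending on $r$. An independent set has $O(1)$ points in a disc of radius $r$, and $O(\ell)$ points within distance $r$ of the boundary of an $\ell$-block $B$. Also, a maximal independent subset of any set of vertices dominates that set.

Adding a point increases either number by at most one, and does not decrease the independence number. It decreases the domination number by at most a constant, because the new point can be replaced by a maximal independent set of its neighbors. This gives \eqref{addone}, and shows that $x_B$ may be ignored in \eqref{perim}.

Both numbers satisfy $H(\cX)\le H(\cX\cap B)+H(\cX\setminus B)$. For the reverse inequality, two independent sets on the two sides of $\partial B$ can be merged after deleting their $O(\ell)$ points within distance $r$ of $\partial B$. A dominating set can be split after adding, on each side, a maximal independent set of the points within distance $r$ of $\partial B$. This proves \eqref{perim}.
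\end{proof}

For these two statistics we have not proved that $\sigma>0$.

\end{document}
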